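# Noncommutative localisation and the Farrell–Jones conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $K$-theoretic Farrell–Jones conjecture, with arbitrary coefficients, is inherited by amalgamated free products and HNN extensions over any subgroup with a finite-dimensional classifying space for proper actions. It therefore passes from such a group $N$ to every $N\rtimes\mathbb Z$, and it holds for all one-relator groups and all poly-free groups.

The main step does not assume the conjecture. If $G$ has a finite-dimensional classifying space for proper actions, then the cofibre of its assembly map is unchanged when a polynomial variable is adjoined to the coefficients. The proof presents the coefficients as a localisation of a directed category and studies the kernel.

## Introduction

One reason to want a localisation sequence for noncommutative rings is that it lets us cut groups into pieces. Up to Morita equivalence, the group ring of an amalgamated product or HNN extension is a Cohn localisation of a triangular matrix ring [Sc], [Ra]. The theorem of Neeman and Ranicki [NR] then expresses its $K$-theory in terms of the pieces and a category of torsion objects. The difficulty lies in this last category, which contributes Waldhausen's Nil groups.

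Waldhausen [Wa] proved that these vanish when the group ring of the edge group is regular coherent. Vogel conjectured that coherence is unnecessary; see [Bi]. In the presence of torsion or singular coefficients the Nil groups need not vanish at all. The Farrell–Jones conjecture then predicts that they come from virtually cyclic subgroups. In this article we prove that prediction, for all coefficients, whenever the edge groups are finite-dimensional.

We begin with the definitions.

**Definition 0.1.** A *$G$-category* $\mathcal C$ is a small, idempotent complete, stable $\infty$-category with an action of the group $G$. For $H\le G$, the *crossed product* $\mathcal C_H$ is the colimit of the action of $H$. We write $\Phi_G(\mathcal C)$ for the cofibre of the assembly map
$$\operatorname*{colim}_{G/V}K(\mathcal C_V)\longrightarrow K(\mathcal C_G).$$
Here $K$ is nonconnective $K$-theory, and the colimit is over the orbits with virtually cyclic isotropy. The group $G$ *satisfies the Farrell–Jones conjecture* if $\Phi_G(\mathcal C)=0$ for all $\mathcal C$.

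If $\mathcal C=\operatorname{Perf}R$ with trivial action, then $\mathcal C_H=\operatorname{Perf}R[H]$. This form of the conjecture [BKW] includes the one with coefficients in additive categories [BR].

**Definition 0.2.** A group $G$ is *finite-dimensional* if its classifying space for proper actions $\underline EG$ has a finite-dimensional model. For torsion-free $G$ this means finite cohomological dimension.

All actions on trees will be without inversions. Our main result is the following.

**Theorem 0.3.** *Let $G$ act on a tree with finite-dimensional edge stabilisers. Let $\mathcal C$ be a $G$-category such that $\Phi_H(\mathcal C)=0$ for every subgroup $H$ that fixes a vertex. Then $\Phi_G(\mathcal C)=0$.*

**Corollary 0.4.** *The following groups satisfy the Farrell–Jones conjecture.*

1. *Amalgamated products $A*_CB$ and HNN extensions $A*_C$, where $A$ and $B$ satisfy it and $C$ is finite-dimensional.*
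2. *Any group $\Gamma$ with a homomorphism to a group satisfying it, such that the preimage of each finite subgroup is finite-dimensional and satisfies it. An example is $N\rtimes\mathbb Z$, where $N$ is finite-dimensional and satisfies it.*
3. *All one-relator groups and all poly-free groups.*

*The same holds if the conjecture is read, in both hypothesis and conclusion, with coefficients in additive categories.*

There is a substantial literature on special cases. It treats graphs of abelian groups [GMR], acylindrical actions on trees [Kn], hyperbolic-by-cyclic groups [BFW] and normally poly-free groups [BKWu]. These results need geometric information about the groups or about the action, whereas Theorem 0.3 needs only finite dimension. Bartels and Lück [BL] proved inheritance along all trees for homotopy $K$-theory $KH$, which does not see the Nil groups.

Theorem 0.3 is deduced from a statement about all finite-dimensional groups, including those for which the conjecture is unknown.

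**Theorem 0.5.** *If $G$ is finite-dimensional, then for every $G$-category $\mathcal C$ the map*
$$\Phi_G(\mathcal C)\longrightarrow\Phi_G(\mathcal C[t])$$
*is an equivalence.*

**Remark 0.6.** Equivalently, the assembly map for $NK$ is an equivalence for these groups. For $\mathbb Z$-linear coefficients, applying the theorem to the algebraic simplices shows that the assembly maps for $K$ and $KH$ have the same cofibre.

The deduction of Theorem 0.3 runs as follows. The torsion category of a tree consists of nilpotent representations of a quiver. Multiplying the structure maps by $t$ gives a homotopy, as in [BL], and Theorem 0.5 allows us to use it. A covering of the quiver removes any need for the vertex groups to be finite-dimensional.

The proof of Theorem 0.5 has three steps. First, any $G$-category is a localisation of a directed one. The kernel $\mathcal A$ has strong finiteness properties, and it carries the whole obstruction. Second, we place the crossed product of $\mathcal A$ in another localisation sequence
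$$\mathcal R_G\longrightarrow\mathcal P_G\longrightarrow\mathcal A_G.$$
The middle term is built from nilpotent extensions of semisimple categories, so trace methods apply to it. Third, we show that $NK_i(\mathcal R_G)=0$ for large $i$, with a bound depending only on the dimension of $G$. Since coefficients can be suspended as often as we please, a result in high degrees is enough.

The third step rests on Lemma 3.3. It says that the effect on $K$-theory of attaching a cell can be computed in any category through which the cell factors.

Several ideas are borrowed.

- Lemma 3.3 is a variant of the constructions of Land and Tamme [LT1], [LT2]. The use of such constructions in dévissage is due to Burklund and Levy [BuL] and Efimov [E2].
- Directed presentations go back to [NRS] for algebras, and appear in [E1] for categories.
- The $t$-structure in Lemma 6.3 is that of Neeman [Ne], in the stable form of [RSW1].
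- Lemma 7.2 follows an idea of Meyer and Nest [MN].

We prove nothing about $L$-theory, and we do not know whether the hypothesis on the edge groups can be removed. Apart from standard facts about stable $\infty$-categories and assembly maps, the $K$-theoretic results we use are stated in Section 2.

## 1. Notation, and a reminder of crossed products

A *category* is a small, idempotent complete, stable $\infty$-category, unless it is called additive or wears a hat. We write $\widehat{\mathcal D}$ for the Ind-completion of $\mathcal D$, and call a functor *continuous* if it preserves colimits. Mapping spectra are denoted $\operatorname{map}$, and $\operatorname{Hom}=\pi_0\operatorname{map}$. We index $t$-structures cohomologically.

An exact functor $f:\mathcal D\to\mathcal D'$ extends to Ind-completions, where it has a continuous right adjoint $f^R$. We put
$$I_f=\operatorname{cof}(1\to f^Rf).$$
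We call $f$ *generating* if its image generates $\mathcal D'$ as a thick subcategory.

A sequence $\mathcal A\to\mathcal B\to\mathcal C$ is *exact* if $\mathcal A$ is a thick subcategory and $\mathcal C$ is the idempotent completion of $\mathcal B/\mathcal A$. Then $\widehat{\mathcal C}$ is the right orthogonal of $\mathcal A$ in $\widehat{\mathcal B}$; see [NR, Section 3]. The functor $K$ takes exact sequences to fibre sequences and commutes with filtered colimits.

We put $\mathcal D[t]=\mathcal D\otimes\operatorname{Perf}\mathbb S[t]$, where $\mathbb S[t]=\Sigma^\infty_+\mathbb N$. The cofibre of $K(\mathcal D)\to K(\mathcal D[t])$ is $NK(\mathcal D)$, and $N\Phi_G$ is defined in the same way.

For an additive $\infty$-category $\mathcal E$, let $\operatorname{Perf}\mathcal E$ be the category of compact additive functors from $\mathcal E^{op}$ to spectra. A category generated by objects with connective mapping spectra is $\operatorname{Perf}\mathcal E$, where $\mathcal E$ is the additive subcategory they span.

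**Reminder 1.1.** For a $G$-set $X$, let $\mathcal C_X$ be the colimit of $\mathcal C$ over the action groupoid of $X$, so that $\mathcal C_{G/H}=\mathcal C_H$. The functor $\mathcal C\mapsto\mathcal C_X$ preserves exact sequences and filtered colimits.

The Ind-completion of $\mathcal C_H$ consists of the $H$-equivariant objects of $\widehat{\mathcal C}$. Induction is left adjoint to restriction, and the two satisfy the Mackey formula. In particular
$$\operatorname{map}_{\mathcal C_H}(\operatorname{ind}M,\operatorname{ind}N)=\bigoplus_{h\in H}\operatorname{map}_{\mathcal C}(M,hN).$$
For a subgroup of finite index, restriction preserves compact objects and is also left adjoint to induction.

**Reminder 1.2.** A functor from $G$-sets to spectra that takes disjoint unions to sums extends to a colimit-preserving functor on $G$-spaces. Its assembly map is its value on $E_{vc}G\to\mathrm{pt}$, where $E_{vc}G$ is the classifying space for the virtually cyclic subgroups. The following formal properties are standard; compare [BR], [BKW].

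1. $\Phi_G$ takes exact sequences to fibre sequences and commutes with filtered colimits.
2. $\Phi_G(\operatorname{Ind}_H^G\mathcal D)\simeq\Phi_H(\mathcal D)$. This is zero if $H$ is virtually cyclic.
3. $\Phi_G(\mathcal C)$ is the colimit of $\Phi_H(\mathcal C)$ over the finitely generated subgroups $H$.
4. Let $p:\Gamma\to G$ be a homomorphism, and let $\mathcal D$ be a $\Gamma$-category with $\Phi_H(\mathcal D)=0$ for all $H\le\Gamma$. Then $\Phi_G(p_!\mathcal D)=0$, where $p_!$ is left Kan extension. Indeed $(p_!\mathcal D)_X=\mathcal D_{p^*X}$, and the transitivity principle applies to the family classified by $p^*E_{vc}G$.
5. The conjecture passes to subgroups. It holds for $\Gamma$ if it holds for $G$ and for the preimages under $p$ of all virtually cyclic subgroups.

Subgroups of finite-dimensional groups are finite-dimensional. So is a group that acts cocompactly on a tree with finite-dimensional stabilisers [Lü].

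## 2. Preliminaries, based on dévissage and on traces

We need dévissage in the following form [BuL, Theorem 1.3].

**Theorem 2.1 (Burklund–Levy).** *Let $\mathcal S$ have a bounded $t$-structure. Suppose $w:\mathcal S\to\mathcal S'$ is generating, and fully faithful on the heart. Then $K_i(w)$ is an isomorphism for $i\ge0$, and $K_{-1}(\mathcal S)=K_{-1}(\mathcal S')=0$.*

In particular $\pi_i\operatorname{cof}K(w)=0$ for $i\ge0$. The functor $w$ is fully faithful on the heart whenever $I_w$ takes the heart into $\widehat{\mathcal S}^{\ge1}$.

An additive functor is a *nilpotent extension* if it is essentially surjective and surjective on $\operatorname{Hom}$ groups, and if for some $n$ every composite of $n$ morphisms in its kernel vanishes.

**Theorem 2.2.** *For a nilpotent extension of additive $\infty$-categories, relative $K$-theory is naturally equivalent to relative $TC$. Rationally, it is naturally equivalent to the suspension of the relative term of $(THH\otimes\mathbb Q)_{hS^1}$.*

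For ring spectra these are the theorems of Dundas–Goodwillie–McCarthy [DGM] and Goodwillie [Go]. For the passage to additive $\infty$-categories see [LT1, Section 3] and [ES]. We also use a result from [CMM, Section 2].

**Theorem 2.3 (Clausen–Mathew–Morrow).** *The functor $TC/p$ on connective cyclotomic spectra commutes with all colimits.*

**Proposition 2.4.** *Let $G$ be any group. An equivariant nilpotent extension $\mathcal E\to\mathcal E'$ induces an equivalence $\Phi_G(\operatorname{Perf}\mathcal E)\to\Phi_G(\operatorname{Perf}\mathcal E')$.*

*Proof.* Splitting the cyclic bar construction according to the product of the degrees gives, for any $G$-category $\mathcal C$ and naturally in $X$,
$$THH(\mathcal C_X)\simeq\Big(\bigoplus_{g\in G}X^g_+\wedge THH(\mathcal C;g)\Big)_{hG};$$
compare [LRRV], [CCRY]. Every element of $G$ has contractible fixed set in $E_{vc}G$. So the assembly map for $THH$ is an equivalence.

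The crossed products of $\mathcal E\to\mathcal E'$ by subgroups of $G$ are again nilpotent extensions, and their $THH$ spectra are connective. By Theorems 2.2 and 2.3, the assembly map for relative $K$-theory is an equivalence modulo every prime. By Theorem 2.2 it is also a rational equivalence. Hence it is an equivalence. $\square$

## 3. The machine for attaching cells

No group appears in this section or the next. We say that a functor is *built from* a list of functors if it is a sequential colimit of finite extensions of them.

**Lemma 3.1.** *Let $w:\mathcal S\to\mathcal M$ be exact. Let $\Gamma$ be the colocalisation of $\widehat{\mathcal M}$ onto the localising subcategory generated by the image. Then $\Gamma$ is built from the functors $w(\Sigma I_w)^nw^R$, for $n\ge0$.*

*Proof.* Put $C=\operatorname{cof}(ww^R\to1)$. The map $w^Rww^R\to w^R$ is split by the unit. Hence $w^R\to w^RC$ is null, and $w^RC\simeq\Sigma I_ww^R$.

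It follows that $w^R$ kills the colimit of $1\to C\to C^2\to\cdots$. The fibre of $C^n\to C^{n+1}$ is $ww^RC^n\simeq w(\Sigma I_w)^nw^R$. Therefore $\Gamma=\operatorname{colim}\operatorname{fib}(1\to C^n)$, which has the required form. $\square$

**Definition 3.2.** Let $M$ be a continuous endofunctor of $\widehat{\mathcal D}$, and let $\xi:M\to1$ be a natural transformation. We define $\widehat{\mathcal D}_\xi$ to consist of the objects $X\in\widehat{\mathcal D}$ equipped with a null-homotopy of $\xi_X$.

For example, if $\xi$ is the zero map $\Sigma^{-1}\to1$, a null-homotopy is an endomorphism, and we obtain $\widehat{\mathcal D[t]}$.

**Lemma 3.3.** *Suppose $M=\alpha\beta$, where $\beta:\widehat{\mathcal D}\to\widehat{\mathcal S}$ and $\alpha:\widehat{\mathcal S}\to\widehat{\mathcal D}$ are continuous.*

1. *$\widehat{\mathcal D}_\xi$ is the Ind-completion of a category $\mathcal D_\xi$. The forgetful functor is $e^R$ for a generating functor $e:\mathcal D\to\mathcal D_\xi$.*
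2. *$I_e$ is built from the functors $(\Sigma M)^n$, for $n\ge1$.*
3. *There is a generating functor $w:\mathcal S\to\mathcal S'$ with $I_w\simeq\beta\alpha$ and*
$$\operatorname{cof}K(e)\simeq\Sigma\operatorname{cof}K(w).$$

Note that we may always take $\mathcal S=\mathcal D$ and $\beta=1$.

*Proof.* Let $\alpha^R$ be the right adjoint of $\alpha$, which need not be continuous. Let $\gamma$ be the fibre of the map $\beta\to\alpha^R$ adjoint to $\xi$. Define $\widehat{\mathcal M}$ to consist of the triples
$$(X\in\widehat{\mathcal D},\quad Z\in\widehat{\mathcal S},\quad Z\to\gamma X).$$
It is stable, and colimits are computed in $X$ and $Z$ separately. So we have three continuous functors
$$\mathsf x=X,\qquad \mathsf z=Z,\qquad \mathsf y=\operatorname{cof}(Z\to\beta X).$$

The functor $\mathsf x$ has the fully faithful left adjoint $\ell X=(X,0)$. Define
$$wS=\big(\alpha S,\ \Sigma^{-1}S,\ \Sigma^{-1}S\to\Sigma^{-1}\alpha^R\alpha S\to\gamma\alpha S\big).$$
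A map $wS\to(X,Z)$ is the same as a map from $S$ to $\alpha^RX\times_{\Sigma\gamma X}\Sigma Z$. By the octahedral axiom this fibre product is $\mathsf y(X,Z)$. Hence $w$ is left adjoint to $\mathsf y$. We have
$$\mathsf xw=\alpha,\qquad \mathsf y\ell=\beta,\qquad \mathsf zw=\Sigma^{-1}.$$
The cofibre sequence $\beta\mathsf x\to\mathsf y\to\Sigma\mathsf z$ gives $\beta\alpha\to\mathsf yw\to1$, which is split by the unit. Thus $I_w\simeq\beta\alpha$.

The functors $\mathsf x$ and $\mathsf y$ are continuous and jointly conservative. So $\ell\mathcal D$ and $w\mathcal S$ are compact and generate $\widehat{\mathcal M}$. Let $\mathcal M$ be the category of compact objects, and let $\mathcal S'$ be the thick subcategory generated by $w\mathcal S$.

The right orthogonal of $\mathcal S'$ consists of the triples with $Z\simeq\beta X$. For such a triple, the map to $\gamma X$ is a null-homotopy of $\beta X\to\alpha^RX$, that is, of $\xi_X$. So this orthogonal is $\widehat{\mathcal D}_\xi$. We obtain exact sequences
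$$\mathcal S'\to\mathcal M\to\mathcal D_\xi,\qquad\qquad \mathcal D\xrightarrow{\ \ell\ }\mathcal M\xrightarrow{\ \mathsf z\ }\mathcal S,$$
and $e$ is the composite $\mathcal D\to\mathcal M\to\mathcal D_\xi$. This proves (1).

In the notation of Lemma 3.1 we have $I_e\simeq\Sigma\mathsf x\Gamma\ell$. So $I_e$ is built from the functors $\Sigma\alpha(\Sigma\beta\alpha)^n\beta=(\Sigma M)^{n+1}$, which proves (2).

Finally, the two exact sequences identify $\operatorname{cof}K(e)$ with the cofibre of $K(\mathsf z):K(\mathcal S')\to K(\mathcal S)$. The composite $\mathsf zw$ is an equivalence, and (3) follows. $\square$

**Lemma 3.4.** *Let $\xi:M\to1$ be given.*

1. *Let $M'\to M\to M''$ be a cofibre sequence, let $\xi'$ be the restriction of $\xi$ to $M'$, and let $e:\mathcal D\to\mathcal D_{\xi'}$. Then $\mathcal D_\xi\simeq(\mathcal D_{\xi'})_{\xi''}$ for some $\xi'':eM''e^R\to1$.*
2. *If $M=\operatorname{colim}M_n$, and $\xi_n$ is the restriction of $\xi$ to $M_n$, then $\mathcal D_\xi\simeq\operatorname{colim}\mathcal D_{\xi_n}$.*

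*Proof.* A null-homotopy of $\xi'_X$ determines a map $M''X\to X$. This is a natural transformation $M''e^R\to e^R$, and we let $\xi''$ be its adjoint. To extend the null-homotopy over $MX$ is to give a null-homotopy of $M''X\to X$. This proves (1).

For (2), observe that $\widehat{\mathcal D}_\xi$ is the limit of the $\widehat{\mathcal D}_{\xi_n}$ along the forgetful functors. Colimits of categories are computed by such limits of right adjoints. $\square$

The next lemma lets us approximate any generating functor by cell attachments.

**Lemma 3.5.** *Let $f:\mathcal D\to\mathcal D'$ be generating. Put $I=I_f$, and let $\xi:\Sigma^{-1}I\to1$ be the boundary map. Then $f$ factors as $\mathcal D\xrightarrow{e}\mathcal D_\xi\xrightarrow{f_1}\mathcal D'$, with the following properties.*

1. *For each $P\in\widehat{\mathcal D}_\xi$ we have $e^RI_{f_1}P\simeq\Sigma I^2e^RP$.*
2. *Every morphism in $\mathcal D'$ between objects coming from $\mathcal D$ lifts to $\mathcal D_\xi$. Every morphism killed by $f$ is killed by $e$.*

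*Proof.* Put $T=f^Rf$, with unit $\eta$. An object of $\widehat{\mathcal D}_\xi$ is a pair $(X,r)$, where $r:TX\to X$ is a retraction of $\eta_X$. It determines a splitting $s:IX\to TX$ with $rs=0$. The spectrum of maps $(X,r)\to(X',r')$ is the fibre of
$$\operatorname{map}(X,X')\to\operatorname{map}(IX,X'),\qquad u\mapsto r'\,T(u)\,s.$$

For $Y\in\widehat{\mathcal D}'$, the counit equips $f^RY$ with such a retraction. This defines a continuous functor $f_1^R$. By the formula for mapping spectra it has the left adjoint
$$f_1(X,r)=\operatorname{cof}(\tilde s:fIX\to fX),$$
where $\tilde s$ is adjoint to $s$. This left adjoint preserves compact objects, and $f_1e\simeq f$.

The unit of the adjunction has underlying map $X\to TX\to\operatorname{cof}(f^R\tilde s)$. Now $s=f^R\tilde s\circ\eta_{IX}$, and $X\to\operatorname{cof}(s)$ is an equivalence. By the octahedral axiom the cofibre of the unit is $\Sigma\operatorname{cof}(\eta_{IX})=\Sigma I^2X$. This proves (1).

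For (2), let $r$ be the structure map of $eX$. Consider
$$\lambda:TX\longrightarrow Te^ReX\xrightarrow{\ r\ }e^ReX.$$
The composite $\lambda\eta_X$ is the unit $X\to e^ReX$. The composite of $\lambda$ with the natural map $e^ReX\to TX$ is the identity, by a triangle identity. Applying $\operatorname{Hom}(X',-)$ for $X'\in\mathcal D$ gives both assertions. $\square$

## 4. Nil groups in high degrees

**Definition 4.1.** A *marking* of $\mathcal D$ is a class of objects of $\widehat{\mathcal D}$, containing $0$ and closed under filtered colimits, extensions and $\Sigma^{-1}$. A continuous functor is *left exact* if it preserves the markings. A *$t$-category* is a category $\mathcal S$ with a bounded $t$-structure, marked by $\widehat{\mathcal S}^{\ge0}$.

Let $\mathcal D$ be marked and let $j\ge0$. A generating functor $f:\mathcal D\to\mathcal D'$ has *level $j$* if $\Sigma^jI_f$ is left exact. We then mark the objects $Y\in\widehat{\mathcal D}'$ for which $f^RY$ is marked. With this marking both $f$ and $f^R$ are left exact.

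**Definition 4.2.** The *cellular* endofunctors of $\widehat{\mathcal D}$ form the smallest class that is closed under extensions and sequential colimits, and contains every composite of left exact functors
$$\widehat{\mathcal D}\xrightarrow{\ \beta\ }\widehat{\mathcal S}\xrightarrow{\ \alpha\ }\widehat{\mathcal D}$$
with $\mathcal S$ a $t$-category. We write $\dim\mathcal D\le d$ if $\Sigma^{-d}$ is cellular.

Cellular functors are left exact. If $M$ is cellular and $A$, $B$ are left exact, then $AMB$ is cellular whenever it is an endofunctor.

**Lemma 4.3.** *If $\dim\mathcal D\le d$ and $f:\mathcal D\to\mathcal D'$ has level $1$, then $\dim\mathcal D'\le d$.*

*Proof.* By Lemma 3.1, the endofunctor $\Sigma^{-d}$ of $\widehat{\mathcal D}'$ is built from the functors $f(\Sigma I_f)^n\circ\Sigma^{-d}\circ f^R$. These are cellular. $\square$

**Lemma 4.4.** *Let $M$ be cellular, and let $\xi:\Sigma^{-1}M\to1$. Then $e:\mathcal D\to\mathcal D_\xi$ satisfies $\pi_i\operatorname{cof}K(e)=0$ for $i\ge1$.*

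*Proof.* Call a left exact functor $M$ *good* if the conclusion holds for every map $\Sigma^{-1}AMB\to1$, where $AMB$ is an endofunctor of any marked category and $A$, $B$ are left exact.

Suppose $M=\alpha\beta$ factors through a $t$-category $\mathcal S$ as in Definition 4.2. Lemma 3.3 gives $w:\mathcal S\to\mathcal S'$ with $I_w\simeq\Sigma^{-1}\beta BA\alpha$. This takes the heart into $\widehat{\mathcal S}^{\ge1}$. By Theorem 2.1 and Lemma 3.3(3), $M$ is good.

Attaching $\Sigma^{-1}AMB$, with $M$ left exact, gives a functor of level $0$ by Lemma 3.3(2). So Lemma 3.4 shows that good functors are closed under extensions and sequential colimits. $\square$

**Proposition 4.5.** *Suppose $\dim\mathcal D\le d$, and $f:\mathcal D\to\mathcal D'$ has level $j$, where $1\le j\le d$. Then $\pi_i\operatorname{cof}K(f)=0$ for $i>d-j$.*

*Proof.* Iterating Lemma 3.5 gives
$$\mathcal D=\mathcal D_0\xrightarrow{e_0}\mathcal D_1\xrightarrow{e_1}\cdots\longrightarrow\mathcal D'.$$
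By part (2) of that lemma, $\mathcal D'$ is the colimit. Let $I_n$ be the functor associated with $\mathcal D_n\to\mathcal D'$.

If $\Sigma^jI_n$ is left exact, then $e_n$ has level $j$ by Lemma 3.3(2). Moreover
$$\Sigma^j\Sigma I_n^2=\Sigma^{1-j}(\Sigma^jI_n)^2$$
is left exact, because $j\ge1$. So $\Sigma^jI_{n+1}$ is left exact by Lemma 3.5(1). By induction all the $e_n$ have level $j$, and Lemma 4.3 gives $\dim\mathcal D_n\le d$.

It suffices to prove the bound for each $e_n$. We use descending induction on $j$.

**Case 1:** $j=d$. Then $I_n=(\Sigma^dI_n)\circ\Sigma^{-d}$ is cellular, and Lemma 4.4 applies.

**Case 2:** $j<d$. Apply Lemma 3.3 with $\mathcal S=\mathcal D_n$ and $\beta=1$. We obtain a functor $w$ out of $\mathcal D_n$ with $I_w\simeq\Sigma^{-1}I_n$, so $w$ has level $j+1$. By induction $\pi_i\operatorname{cof}K(w)=0$ for $i>d-j-1$. Suspending gives the bound for $e_n$. $\square$

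**Corollary 4.6.** *If $\dim\mathcal D\le d$, with $d\ge1$, then $NK_i(\mathcal D)=0$ for $i>d$.*

*Proof.* Apply Lemma 3.3 to $0:\Sigma^{-1}\to1$. It gives $NK(\mathcal D)\simeq\Sigma\operatorname{cof}K(w)$, where $w$ has level $1$. $\square$

## 5. The case of connective, Hom-finite coefficients

**Definition 5.1.** An invariant set of objects in a $G$-category is *Hom-finite* if the groups $\bigoplus_{g\in G}\operatorname{Hom}(M,gN)$, for $M$ and $N$ in the set, are either all finite or all finite-dimensional rational vector spaces. A $G$-category is Hom-finite if the set of all its objects is.

**Proposition 5.2.** *Let $G$ be any group. Suppose the $G$-category $\mathcal Q$ is generated by an invariant, Hom-finite set of objects with connective mapping spectra. Then $\Phi_G(\mathcal Q)=\Phi_G(\mathcal Q[t])=0$.*

*Proof.* By passing to a filtered colimit we may assume that the generators are the translates of one object $M$. Write $\mathcal Q=\operatorname{Perf}\mathcal E$, where $\mathcal E$ consists of the summands of finite sums of these translates. Its homotopy category has Artinian endomorphism rings. Let $J$ be its radical, and let $\overline{\mathcal E}$ be the semisimple quotient.

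We claim that $J$ is nilpotent. The groups $\bigoplus_gJ^n(M,gM)$ decrease, so for some $n$ we have $J^n(M,-)=J^{n+1}(M,-)$. Let $M'$ be the sum of the finitely many $gM$ with $\operatorname{Hom}(M,gM)\ne0$. Then $J^n(M,M')$ is a module over the Artinian ring $\operatorname{End}(M')$, and it equals its own radical. So it vanishes, and by invariance $J^n=0$.

Thus $\mathcal E\to\overline{\mathcal E}$ is a nilpotent extension, and it remains one after adjoining $t$. By Proposition 2.4 we may replace $\mathcal E$ by $\overline{\mathcal E}$.

The category $\overline{\mathcal E}$ is a direct sum indexed by the isomorphism classes of its simple objects. The group $G$ permutes these classes, with finite stabilisers by Hom-finiteness. So $\overline{\mathcal E}$ is a sum of categories induced from finite subgroups, and Reminder 1.2(2) completes the proof. $\square$

## 6. The case of stable, Hom-finite coefficients

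In this section $\mathcal A$ is a Hom-finite $G$-category. Homomorphism groups in $\mathcal A_G$ are then also finite, or finite-dimensional, by Reminder 1.1. The letters $Q$ and $Q'$ denote finite subgroups.

**Construction 6.1.** For $H\le G$, let $\mathcal E_H\subset\mathcal A_H$ consist of the summands of finite sums of objects induced from finite subgroups of $H$. It is closed under $\Sigma^{\pm1}$. We regard it as an additive $\infty$-category and put $\mathcal P_H=\operatorname{Perf}\mathcal E_H$.

There is a restricted Yoneda functor
$$y:\widehat{\mathcal A}_H\to\widehat{\mathcal P}_H,\qquad yN=\tau_{\ge0}\operatorname{map}(-,N),$$
where $\tau_{\ge0}$ is the connective cover. It preserves direct sums. The inclusion of $\mathcal E_H$ extends to $q:\mathcal P_H\to\mathcal A_H$, naturally in $G/H$.

For $N\in\mathcal E_H$, the discrete functor
$$\operatorname{Hom}(-,N)=\operatorname{cof}\big(\Sigma y(\Sigma^{-1}N)\to yN\big)$$
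is compact and is killed by $q$. Let $\mathcal R_H\subset\mathcal P_H$ be the thick subcategory generated by these functors.

**Lemma 6.2.** *The sequence $\mathcal R_H\to\mathcal P_H\to\mathcal A_H$ is exact.*

*Proof.* For $N\in\mathcal E_H$ we have
$$q^RN=\operatorname{map}(-,N)=\operatorname{colim}_n\Sigma^{-n}y(\Sigma^nN).$$
So the cofibre of $yN\to q^RN$ lies in $\widehat{\mathcal R}_H$. Hence the counit $qq^R\to1$ is an equivalence on generators, and the unit $1\to q^Rq$ has cofibre in $\widehat{\mathcal R}_H$ on generators. By continuity both statements hold on all objects. $\square$

We mark $\mathcal R_H$ by the functors whose values have no positive homotopy groups.

**Lemma 6.3.** *For finite $Q$, the category $\mathcal R_Q$ is a $t$-category.*

*Proof.* Here $\mathcal E_Q=\mathcal A_Q$ is stable. The finitely presented functors on its homotopy category are therefore closed under kernels, cokernels and extensions among all additive functors. It follows that each object of $\mathcal R_Q$ is bounded, with finitely presented homotopy groups.

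Conversely, let $A\to B\to C$ be a fibre sequence in $\mathcal A_Q$. The cokernel of $\operatorname{Hom}(-,B)\to\operatorname{Hom}(-,C)$ is the total cofibre of $yA\to yB\to yC$. It is compact and killed by $q$, so it lies in $\mathcal R_Q$.

Thus Postnikov truncation preserves $\mathcal R_Q$ and defines a bounded $t$-structure. Truncation commutes with filtered colimits, so this $t$-structure gives the stated marking. $\square$

For $Q\le H$, let $i:\widehat{\mathcal P}_Q\to\widehat{\mathcal P}_H$ be the functor given by induction, and let $r$ be its right adjoint. We have $ryN=y(\operatorname{res}N)$. Also $iyN=y(\operatorname{ind}N)$ whenever $N$ is a summand of a sum of objects of $\mathcal A_Q$.

**Lemma 6.4.** *The functors $i$ and $r$ restrict to left exact functors between $\widehat{\mathcal R}_Q$ and $\widehat{\mathcal R}_H$.*

*Proof.* Both functors commute with $q$, as one checks on representable functors. So they preserve its kernel. The functor $r$ is given by precomposition, and hence is left exact.

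For $M\in\mathcal A_{Q'}$, the Mackey formula gives $\operatorname{res}_Q\operatorname{ind}_{Q'}M=\bigoplus M_h$, with $M_h\in\mathcal A_Q$. We claim that
$$(iX)(\operatorname{ind}M)\simeq\bigoplus_hX(M_h).$$
For representable $X$ this follows from Reminder 1.1, since induction and restriction between finite groups are adjoint on both sides. Both sides of the formula are continuous in $X$, so it holds in general. Hence $i$ is left exact. $\square$

**Lemma 6.5.** *Each $H$-space $Z$ gives a continuous endofunctor $Z\odot-$ of $\widehat{\mathcal P}_H$. The construction preserves colimits in $Z$, and satisfies*
$$\mathrm{pt}\odot X=X,\qquad H/Q\odot X=irX,\qquad r(Z\odot X)\simeq Z|_Q\odot rX.$$

*Proof.* For an $H$-set $S$ and $N\in\mathcal E_H$, put $S\odot yN=y(S\otimes N)$, where $H$ acts diagonally on $S\otimes N=\bigoplus_SN$. This is additive in $N$ and takes disjoint unions to sums. So it extends to a functor preserving colimits in each variable.

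It suffices to check the formulas on $H$-sets and representable functors. There they follow from $H/Q\otimes N\simeq\operatorname{ind}\operatorname{res}N$ and from the formulas preceding Lemma 6.4. $\square$

In particular, if $Z$ is $Q$-contractible, then $Z\odot X\to X$ is an equivalence on the objects induced from $Q$.

**Lemma 6.6.** *If $\underline EG$ has dimension at most $d$, then $\dim\mathcal R_G\le d$.*

*Proof.* The space $\underline EG$ is $Q$-contractible for every finite $Q$. So $\underline EG\odot-$ is the identity functor. Its skeleta give a filtration of the identity with quotients
$$\Sigma^n\bigoplus ir,\qquad 0\le n\le d,$$
where the sum has one term for each orbit of $n$-cells.

By Lemma 6.4 this filtration restricts to $\widehat{\mathcal R}_G$. Each $\bigoplus ir$ factors by left exact functors through a direct sum of categories $\mathcal R_Q$. By Lemma 6.3 this direct sum is a $t$-category. Hence $\Sigma^{-d}$ is cellular. $\square$

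**Lemma 6.7.** *The map $\operatorname{colim}_{G/V}NK(\mathcal P_V)\to NK(\mathcal P_G)$ is an equivalence.*

*Proof.* Let $\mathcal P^n_H$ be generated by the objects $y(\operatorname{ind}M)$, with $M\in\mathcal A_Q$ and $|Q|\le n$. These subcategories exhaust $\mathcal P_H$. So it suffices to prove the assertion for the quotients $\mathcal Q^n_H=\mathcal P^n_H/\mathcal P_H^{n-1}$.

Fix $n$. For $Q$ of order $n$ put $\mathcal Q_Q=\mathcal Q_Q^n$. The Weyl group $W_Q=N_G(Q)/Q$ acts on it. For $X=G/H$, functoriality in the orbit gives a natural generating functor
$$\bigoplus_{(Q)}(\mathcal Q_Q)_{X^Q}\longrightarrow\mathcal Q_H^n.\tag{$*$}$$
The sum is over conjugacy classes of subgroups of order $n$, and the crossed products are formed for the groups $W_Q$. We show that $(*)$ is fully faithful.

Let $Z$ be the classifying $H$-space for the subgroups of order less than $n$. By Lemma 6.5, $Z\odot-$ is the colocalisation onto $\widehat{\mathcal P}{}^{\,n-1}_H$, and it commutes with restriction. Let $Q,Q'\le H$ have order $n$, and let $M\in\mathcal A_Q$ and $N\in\mathcal A_{Q'}$. Then
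$$\begin{aligned}\operatorname{map}_{\mathcal Q_H^n}(y\operatorname{ind}M,\ y\operatorname{ind}N)&=\operatorname{map}_{\widehat{\mathcal Q}_Q}(yM,\ y\operatorname{res}\operatorname{ind}N)\\&=\bigoplus_{hQ'\,:\ hQ'h^{-1}=Q}\operatorname{map}_{\mathcal Q_Q}(yM,\ y(hN)).\end{aligned}$$
The other terms of the Mackey formula disappear, because they are induced from proper subgroups of $Q$. The last expression is the mapping spectrum on the left of $(*)$. Hence $(*)$ is an equivalence.

The colocalisation $Z\odot-$ preserves connective objects. So the generators $yM$ of $\mathcal Q_Q$ have connective mapping spectra, and their $\operatorname{Hom}$ groups are quotients of those in $\mathcal A_Q$. They are Hom-finite for $W_Q$, since $\bigoplus_{w\in W_Q}\operatorname{Hom}(M,wN)$ is a summand of $\operatorname{Hom}_{\mathcal A_G}(\operatorname{ind}M,\operatorname{ind}N)$.

Finally, $(E_{vc}G)^Q$ is a model for $E_{vc}W_Q$. Thus $(*)$ identifies the assembly map for $\mathcal Q^n$ with the sum of the assembly maps for the $W_Q$-categories $\mathcal Q_Q$. Proposition 5.2 applies to each of them. $\square$

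**Proposition 6.8.** *Suppose $\underline EG$ has dimension at most $d$, with $d\ge1$. Then the map $NK_i(\mathcal A_G)\to\pi_iN\Phi_G(\mathcal A)$ is zero for $i\ge d+2$.*

*Proof.* By Lemma 6.6 and Corollary 4.6 we have $NK_{i-1}(\mathcal R_G)=0$. So $NK_i(\mathcal P_G)\to NK_i(\mathcal A_G)$ is surjective, by Lemma 6.2. By Lemma 6.7 and the naturality of $q$, its image lies in the image of the assembly map. $\square$

## 7. The case of arbitrary coefficients

In this section $\mathcal U$ denotes a category with trivial action.

**Lemma 7.1.** *For every $G$-category $\mathcal C$ there is an exact sequence of $G$-categories $\mathcal A\to\mathcal B\xrightarrow{\pi}\mathcal C$ with the following properties.*

1. *$\Phi_G(\mathcal B\otimes\mathcal U)=0$ for all $\mathcal U$.*
2. *$\bigoplus_g\operatorname{map}(B,gB')$ is a finite spectrum for all $B,B'\in\mathcal B$.*

*Proof.* Start with $\mathcal B_0=0$, and suppose that $\pi:\mathcal B_n\to\mathcal C$ has been constructed. Choose representatives of all pairs $(B\in\mathcal B_n,\ C\to\pi B)$. Let $\mathcal F$ be the free $G$-category on this set. It is a direct sum of copies of finite spectra, permuted freely by $G$.

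The chosen pairs define equivariant functors $b:\mathcal F\to\mathcal B_n$ and $c:\mathcal F\to\mathcal C$, together with a map $c\to\pi b$. Let $\mathcal B_{n+1}$ consist of the triples
$$(P\in\mathcal F,\quad B\in\mathcal B_n,\quad bP\to B),$$
and put $\pi(P,B)=\operatorname{cof}(cP\to\pi B)$. There is an exact sequence $\mathcal B_n\to\mathcal B_{n+1}\to\mathcal F$, and the new $\pi$ extends the old one.

By induction, $\mathcal B_n$ has properties (1) and (2). For (1) use Reminder 1.2. For (2) use the formula
$$\operatorname{map}\big((P,B),(P',B')\big)=\operatorname{map}(P,P')\times_{\operatorname{map}(bP,B')}\operatorname{map}(B,B').$$
Both properties pass to $\mathcal B=\operatorname{colim}\mathcal B_n$.

The functor $\pi$ takes the natural map $\Sigma^{-1}(P,0)\to(0,bP)$ to $cP\to\pi bP$. Hence every map $C\to\pi B$ lifts to a map $U\to B$ in $\mathcal B$, up to an equivalence $\pi U\simeq C$.

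Let $\mathcal A$ be the kernel of $\pi$. Taking $B=0$ shows that $\mathcal B/\mathcal A\to\mathcal C$ is essentially surjective. Given $u:\pi B'\to\pi B$, a lift of $(1,u):\pi B'\to\pi(B'\oplus B)$ is a roof representing $u$. So the functor is full on homotopy categories. A full, conservative, triangulated functor is faithful, and we have an equivalence. $\square$

**Lemma 7.2.** *For every $G$-category $\mathcal C$ there is a $G$-category $\mathcal C'$ such that, naturally in $\mathcal U$,*
$$\Phi_G(\mathcal C\otimes\mathcal U)\simeq\Phi_G(\mathcal C'\otimes\mathcal U),$$
*and $K(\mathcal C'_V\otimes\mathcal U)=0$ for all virtually cyclic $V$.*

*Proof.* Let $f:\mathcal I=\bigoplus_V\operatorname{Ind}_V^G\operatorname{Res}_V\mathcal C\to\mathcal C$ be the counit. We form its cone as in [RSW2].

Let $\mathcal I^+$ be the category of $\aleph_1$-compact objects of $\widehat{\mathcal I}$. It has an equivariant Eilenberg swindle. Let $\mathcal Z$ consist of the triples $(C\in\mathcal C,\ P\in\mathcal I^+,\ C\to fP)$. The inclusion $C\mapsto(C,0)$ and the projection $\mathcal Z\to\mathcal C$ induce inverse equivalences on all the $K$-theory spectra in question.

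The functor $P\mapsto(fP,P,1)$ embeds $\mathcal I$ in $\mathcal Z$, and its composite with the projection is $f$. Put $\mathcal C^{(1)}=\mathcal Z/\mathcal I$. By Reminder 1.2(2), the functor $\mathcal C\to\mathcal C^{(1)}$ is an equivalence on $\Phi_G(-\otimes\mathcal U)$. It is zero on $K_*((-)_V\otimes\mathcal U)$, because $f$ has a $V$-equivariant section.

Iterate the construction, and let $\mathcal C'$ be the colimit. $\square$

*Proof of Theorem 0.5.* There is an exact sequence
$$\{\text{finite torsion spectra}\}\longrightarrow\{\text{finite spectra}\}\longrightarrow\operatorname{Perf}\mathbb Q.$$
So it suffices to prove $\pi_iN\Phi_G(\mathcal C\otimes\mathcal U)=0$ for all $\mathcal C$ and $i$, where $\mathcal U$ is one of the two outer terms.

Choose $d\ge1$ bounding the dimension of $\underline EG$. Replacing $\mathcal C$ by $\mathcal C^+/\mathcal C$ suspends $N\Phi_G$, so we may assume $i\ge d+3$. By Lemma 7.2, applied to $\mathcal U$ and $\mathcal U[t]$, we may also assume that the source of the assembly map vanishes.

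Now take the sequence of Lemma 7.1 and tensor it with $\mathcal U$. The boundary maps give a commutative square
$$\begin{array}{ccc}NK_i(\mathcal C_G\otimes\mathcal U)&\longrightarrow&NK_{i-1}(\mathcal A_G\otimes\mathcal U)\\[2pt]\downarrow&&\downarrow\\[2pt]\pi_iN\Phi_G(\mathcal C\otimes\mathcal U)&\longrightarrow&\pi_{i-1}N\Phi_G(\mathcal A\otimes\mathcal U).\end{array}$$
The left map is an isomorphism by our assumption. The bottom map is an isomorphism by Lemma 7.1(1).

Homotopy groups of finite spectra are finitely generated. So Lemma 7.1(2) shows that $\mathcal A\otimes\mathcal U$ is Hom-finite. By Proposition 6.8 the right map is zero. Hence the bottom left group vanishes. $\square$

## 8. Groups acting on trees

Let $\Xi$ be a quiver with vertex set $\Xi_0$. Consider families of spectra $(X_x)_{x\in\Xi_0}$ equipped with maps
$$\phi_x:X_x\longrightarrow\bigoplus_{x\to x'}X_{x'},$$
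where the sum is over the arrows leaving $x$. Let $S_x$ be the family which is $\mathbb S$ at $x$ and zero elsewhere, with $\phi=0$. Then
$$\operatorname{map}(S_x,X)=\operatorname{fib}(\phi_x),$$
so $S_x$ is compact. We write $\mathcal N(\Xi)$ for the thick subcategory generated by the $S_x$.

**Lemma 8.1.** *Let $H$ act on $\Xi$, and suppose that its finitely generated subgroups are finite-dimensional. Let $\mathcal C$ be an $H$-category with $\Phi_{H_x}(\mathcal C)=0$ for all $x\in\Xi_0$. Then $\Phi_H(\mathcal C\otimes\mathcal N(\Xi))=0$.*

*Proof.* Write $\mathcal N=\mathcal N(\Xi)$. The formula $(X,\phi)\mapsto(X\otimes\mathbb S[t],\ \phi\otimes t)$ takes $S_x$ to $S_x\otimes\mathbb S[t]$. So it defines an equivariant functor $\mathcal N\to\mathcal N[t]$.

By Theorem 0.5 and Reminder 1.2(3), the inclusion $\mathcal N\to\mathcal N[t]$ is an equivalence on $\Phi_H(\mathcal C\otimes-)$. Evaluation at $t=0$ and evaluation at $t=1$ are both retractions of it, so they induce the same map.

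It follows that the identity of $\Phi_H(\mathcal C\otimes\mathcal N)$ is also induced by $(X,\phi)\mapsto(X,0)$. This map factors through
$$\Phi_H\Big(\bigoplus_{\Xi_0}\mathcal C\Big)=\bigoplus_{x\in\Xi_0/H}\Phi_{H_x}(\mathcal C)=0.\qquad\square$$

Now let $G$ act on a tree $T$. An oriented edge $h$ has an origin $o(h)$, a target $\tau(h)$, an underlying edge $|h|$ and a reverse $\bar h$. Let $\Xi_T$ be the quiver whose vertices are the oriented edges, with one arrow $h\to h'$ whenever $\tau(h')=o(h)$ and $h'\ne\bar h$.

**Lemma 8.2.** *Let $\mathcal C$ be a $G$-category with $\Phi_H(\mathcal C)=0$ for the vertex and edge stabilisers $H$. Then*
$$\Phi_G(\mathcal C)\simeq\Sigma\,\Phi_G(\mathcal C\otimes\mathcal N(\Xi_T)).$$

*Proof.* Let $\widehat{\mathcal T}$ consist of the diagrams of spectra with a map $Y_e\to Y_v$ for each endpoint $v$ of each edge $e$. Let $P_v$ and $P_e$ be the compact objects corepresenting the evaluations.

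The $P_v$ generate a direct sum of copies of finite spectra, indexed by the vertices. The quotient of $\mathcal T$ by this subcategory is a direct sum indexed by the edges. Hence $\Phi_G(\mathcal C\otimes\mathcal T)=0$.

Put $\sigma_h=\operatorname{cof}(P_{o(h)}\to P_{|h|})$. The right orthogonal of the $\sigma_h$ consists of the locally constant diagrams. Since $T$ is contractible, these are constant. So there is an exact sequence of $G$-categories
$$\langle\sigma_h\rangle\longrightarrow\mathcal T\longrightarrow\{\text{finite spectra}\},$$
with trivial action on the last term. It remains to identify $\langle\sigma_h\rangle$ with $\mathcal N(\Xi_T)$.

Given $(X,\phi)$, define a diagram $JX$ by
$$(JX)_{|h|}=X_h\oplus X_{\bar h},\qquad (JX)_v=\bigoplus_{\tau(h)=v}X_h.$$
The map $(JX)_{|h|}\to(JX)_{o(h)}$ is the inclusion on $X_{\bar h}$, and is $\phi_h$ on $X_h$. The functor $J$ is exact and equivariant, and $JS_h=\sigma_h$. Moreover
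$$\operatorname{map}(\sigma_h,JX)=\operatorname{fib}\big((JX)_{|h|}\to(JX)_{o(h)}\big)\simeq\operatorname{fib}(\phi_h)=\operatorname{map}(S_h,X).$$

Under this identification, the map induced by $J$ is given by an element of $\operatorname{Hom}(S_h,S_h)=\mathbb Z$. This element is a unit, since $J$ preserves identity maps. Hence $J$ is fully faithful on $\mathcal N(\Xi_T)$, with image $\langle\sigma_h\rangle$. $\square$

*Proof of Theorem 0.3.* By Lemma 8.2 we must show that $\Phi_G(\mathcal C\otimes\mathcal N(\Xi_T))=0$. The category $\mathcal N(\Xi_T)$ is a direct sum over the components of the quiver. We may therefore replace $\Xi_T$ by the $G$-orbit $\Xi'$ of one component $\Xi$.

Let $\widetilde\Xi$ be the universal cover of $\Xi$. Let $\Gamma$ be the group of pairs consisting of an element of $G$ preserving $\Xi$ and a lift of its action to $\widetilde\Xi$. Let $p:\Gamma\to G$ be the projection.

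Summation over the fibres of the covering defines an equivariant, generating functor
$$p_!\,\mathcal N(\widetilde\Xi)\longrightarrow\mathcal N(\Xi').$$
The spectrum $\operatorname{map}(S_x,S_{x'})$ has one summand $\mathbb S$ if $x=x'$, and one summand $\Sigma^{-1}\mathbb S$ for each arrow $x\to x'$. So unique lifting of arrows shows that the functor is an equivalence.

The group $\Gamma$ acts on the tree $\widetilde\Xi$, and $p$ embeds each vertex stabiliser in an edge stabiliser of $T$. A finitely generated subgroup of $\Gamma$ acts cocompactly on a subtree, so it is finite-dimensional. Lemma 8.1 now gives
$$\Phi_H\big(p^*\mathcal C\otimes\mathcal N(\widetilde\Xi)\big)=0\qquad\text{for all }H\le\Gamma.$$
By Reminder 1.2(4), $\Phi_G$ vanishes on $p_!\big(p^*\mathcal C\otimes\mathcal N(\widetilde\Xi)\big)\simeq\mathcal C\otimes\mathcal N(\Xi')$. $\square$

*Proof of Corollary 0.4.* For (1), apply Theorem 0.3 to the Bass–Serre tree.

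For (2), it suffices by Reminder 1.2(5) to treat the preimage of an infinite virtually cyclic group. Such a group acts on a line with finite stabilisers. Its preimage therefore acts on a line with stabilisers that are finite-dimensional and satisfy the conjecture.

For (3), a poly-free group acts on a tree whose stabilisers are poly-free of shorter length, and these have finite cohomological dimension. A one-relator group either is a free product of cyclic groups, or embeds in an HNN extension, along free subgroups, of a one-relator group with shorter relator [LS, Chapter IV]. In both cases the result follows by induction.

Theorem 0.3 concerns one coefficient category at a time. The same arguments therefore apply to the conjecture with coefficients in additive categories. $\square$
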